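\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\OO{{\mathcal O}}\def\calR{{\mathcal R}}\def\calH{{\mathcal H}}
\def\calB{{\mathcal B}}\def\calS{{\mathcal S}}
\def\gq{{\mathfrak q}}\def\gp{{\mathfrak p}}\def\ga{{\mathfrak a}}
\def\gE{{\mathfrak E}}\def\gM{{\mathfrak M}}
\def\bfn{{\mathbf n}}\def\bfv{{\mathbf v}}\def\bfh{{\mathbf h}}
\def\a{{\alpha}}\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\E}{\mathbb E}

\begin{document}
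\title{A power saving in Weyl's inequality for binary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that
\[
\sum_{1\le x,y\le N}\e(\a F(x,y))\ll_{F,\a,\eps}N^{7/4-1/2500+\eps}
\]
whenever $\a$ is a real algebraic irrational and $F$ is a non-degenerate
integral binary quartic form. This is one case of a power-saving improvement
to Wooley's version of Weyl's inequality, which is uniform in the real number
$\a$ and holds for binary forms of every degree $d\ge4$. We deduce the
asymptotic formula for sums of eight binary quartic forms. The proof needs no
factorization of the denominators approximating $\a$. The saving comes from a
high moment estimate for sums of prime dilates of a theta sum over a quadratic
field.
\end{abstract}

\maketitle

\section{Introduction}

Most applications of the circle method depend on an estimate for an
exponential sum on the minor arcs. The model is Weyl's inequality
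\cite{Weyl1916}, \cite[Lemma~2.4]{Vaughan1997}. Write $\e(z)=\exp(2\pi iz)$,
and suppose that
\begin{equation}\label{eq:approx}
a\in\Z,\qquad q\ge1,\qquad (a,q)=1,\qquad |\a-a/q|\le q^{-2}.
\end{equation}
Then
\begin{equation}\label{eq:weyl}
\sum_{1\le n\le N}\e(\a n^d)\ll N^{1+\eps}
\bigl(q^{-1}+N^{-1}+qN^{-d}\bigr)^{2^{1-d}}.
\end{equation}
Vinogradov's mean value theorem gives more when $d\ge6$, but not in lower
degrees. A recent account of the known bounds may be found in \cite{Hu2026}.

Our subject is the corresponding sum
\[
S_F(\a;N)=\sum_{1\le x,y\le N}\e(\a F(x,y))
\]
for a binary form $F\in\Z[x,y]$ of degree $d$. Such a form is
\emph{non-degenerate} if it is not the $d$th power of a complex linear form.
Chowla and Davenport \cite{Chowla1961} treated cubic forms of nonzero
discriminant. Wooley \cite[Theorem~1]{Wooley1999} then showed that, for every
non-degenerate $F$ of degree $d\ge3$, the hypothesis \eqref{eq:approx} implies
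\begin{equation}\label{eq:wooley}
S_F(\a;N)\ll N^{2+\eps}\bigl(q^{-1}+N^{-1}+qN^{-d}\bigr)^{2^{2-d}}.
\end{equation}
In degree four, the best exponents that \eqref{eq:weyl} and \eqref{eq:wooley}
can give are $7/8$ and $7/4$.

Both have been lowered when $\a$ is a quadratic irrational. Heath-Brown
\cite{Heath2024}, continuing his conditional work on cubic sums
\cite{Heath2010}, replaced $7/8$ by $5/6$. Flores Galiote \cite{Flores2026}
recently replaced $7/4$ by $5/3$. Their arguments use the $q$-analogue of van
der Corput's method, and so require very good approximations to $\a$ whose
denominators factor in a prescribed way. Such approximations are not known to
exist for $\a=2^{1/3}$, and one cannot count on them at a general point of the
minor arcs. We improve \eqref{eq:wooley} without any hypothesis of this kind.

\begin{theorem}\label{thm:main}
Let $F\in\Z[x,y]$ be a non-degenerate form of degree $d\ge4$, and let
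$\a\in\R$ satisfy \eqref{eq:approx}. Then, for every $\eps>0$,
\[
S_F(\a;N)\ll_{F,\eps}N^{2+\eps}
\bigl(q^{-1}+N^{-1-1/625}+qN^{-d}\bigr)^{2^{2-d}}.
\]
\end{theorem}

\begin{corollary}\label{cor:alg}
If $F$ is a non-degenerate quartic form and $\a$ is a real algebraic
irrational, then
\[
S_F(\a;N)\ll_{F,\a,\eps}N^{7/4-1/2500+\eps}.
\]
The same holds for every irrational $\a$ of irrationality exponent less
than $3.99$.
\end{corollary}

On taking $F=x^d+y^d$, one sees that $N^{-1}$ may also be replaced by
$N^{-1-1/625}$ in \eqref{eq:weyl} for $d\ge4$. The theorem is of interest in
small degrees, and above all for $d=4$. For $d\ge8$ Vinogradov's method is
stronger. We have not optimized the constant $1/625$, and for quadratic
irrationals the exponent of \cite{Flores2026} remains better than ours. The
method does not reach $d=3$.

Since Theorem~\ref{thm:main} is uniform in $\a$, it can be used in the circle
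method. The estimates of \cite{Wooley1999} give an asymptotic formula for sums
of nine or more binary quartic forms, and miss the case of eight forms by a
factor $N^\eps$. Vaughan \cite{Vaughan1986} handled the analogous boundary case
of sixteen fourth powers, with a logarithmic saving. We obtain the boundary
case for arbitrary non-degenerate forms.

\begin{theorem}\label{thm:eight}
Let $F_1,\ldots,F_8\in\Z[x,y]$ be non-degenerate quartic forms. Uniformly in
$n\in\Z$, the number of integer solutions of
\[
F_1(x_1,y_1)+\cdots+F_8(x_8,y_8)=n,\qquad 1\le x_i,y_i\le N,
\]
is
\[
\mathfrak S(n)\,\mathfrak J(n/N^4)\,N^{12}+O\bigl(N^{12-1/625+\eps}\bigr).
\]
Here $\mathfrak S$ and $\mathfrak J$ are the usual singular series and
singular integral, defined in \eqref{eq:SJ}, and both converge absolutely.
\end{theorem}

\subsection{Overview of the proof}

Let $K$ be either $\Q$ or a quadratic field. Write $m=[K:\Q]$, let $\OO$ be the
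ring of integers, and put $V=K\otimes\R$. For $x\in V$ set
\[
|x|=\max_\sigma|\sigma x|,\qquad \|x\|=\min_{c\in\OO}|x-c|,\qquad
g(x)=\exp\Bigl(-\sum_\sigma|\sigma x|^2\Bigr),
\]
where $\sigma$ runs over the $m$ embeddings of $K$ in $\C$. Let $\delta_K$
generate the different, and put $\psi(x)=\e(\Tr(x/\delta_K))$. The lattice $\OO$
is then its own dual with respect to $\psi$. We give $V/\OO$ measure one.

Suppose that $d=4$. We difference once, in a fixed direction. This produces
binary cubic sums with leading part $h\a G$, where $1\le h\le N$ and $G$ is a
single cubic form. In general $G$ is the trace of a multiple of a cube from a
quadratic field $K$. Thus we have to bound $N$ cubic Weyl sums in one variable
over $\OO$, on average.

A second differencing leads to the theta sum
\[
\theta(x)=\sum_{n\in\OO}g(n/N)^2\psi(xn^2).
\]
Its typical size is $N^{m/2}$, and estimating each theta sum in absolute value
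gives \eqref{eq:wooley}. We therefore need cancellation between different theta
sums. To find it, we carry out the second differencing with shifts that are
multiples of a small prime $r$. In contrast with \cite{Heath2024,Flores2026},
the step $r$ has nothing to do with $\a$. The resulting inequality holds for
every $r$, and we sum it over $r$ before taking absolute values.

Put
\begin{equation}\label{eq:param}
R=N^{1/75},\qquad P=R^m,\qquad D=NR^{1/2}.
\end{equation}
Fix a set $\calR$ of pairwise non-associate prime elements of $\OO$ such that
\begin{equation}\label{eq:R}
\#\calR\gg P/\log N,\qquad r\equiv1\ (\mathrm{mod}\ 8),\qquad
|\sigma r|\asymp R
\end{equation}
for all $r\in\calR$ and all $\sigma$. The sums that arise are bounded by
\[
\Phi(x)=\frac1{PN^{m/2}}\sup_{s,t\in V}
\Bigl|\sum_{r\in\calR}\psi(sr+tr^3)\,\theta(rx)\Bigr|.
\]
By Minkowski's theorem there is a constant $C_0$ such that, for each $x\in V$,
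one can solve
\begin{equation}\label{eq:dirichlet}
b,c\in\OO,\qquad 0<|b|\le C_0D,\qquad |bx-c|\le1/D.
\end{equation}
Let $\gE\subseteq V/\OO$ be the set of $x$ for which \eqref{eq:dirichlet} has a
solution with $\min_\sigma|\sigma b|\le NR^{1/6}$. Our principal estimate says
that, outside $\gE$, the function $\Phi$ is very rarely large.

\begin{theorem}\label{thm:moment}
There is a constant $C_1$ such that
\[
\int_{(V/\OO)\setminus\gE}
\max\bigl\{\Phi(x)-C_1P^{-1/12},\,0\bigr\}^{100}\dd x\ll N^\eps P^{-46}.
\]
\end{theorem}

We prove this in \S\ref{sec:moment}. To see why it suffices, take $m=2$ and
disregard small powers of $R$. The torus $V/\OO$ divides into about $N^4$ cells
on which $\Phi$ is essentially constant. We need the values of $\Phi$ at about
$N^3$ well-spaced points, so the cells containing them have total measure about
$N^{-1}$. Since $P^{-46}=N^{-92/75}$ is much smaller than this, $\Phi$ is small
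at most of our points. When $d=3$ the variable $h$ is absent and there are only
$N^2$ points, which is too few.

Several of the ideas have earlier sources. Symmetric differencing with a
prescribed step is taken from \cite{Heath2024,Flores2026}. Comparing the prime
dilates of a sequence is familiar from the criterion of Daboussi and K\'atai
\cite{Katai1986}. Our use of high moments of sums of reciprocals follows
Karatsuba \cite{Karatsuba1995}. For $K=\Q$, the values of $\theta$ along an
arithmetic progression correspond to the points on a closed horocycle studied
by Marklof and Str\"ombergsson \cite{Marklof2003}. Hille \cite{Hille2026} has
recently proved equidistribution of these points by means of Hecke averages,
and has deduced Poissonian pair correlation for $\a n^2$ with $\a$
Diophantine. Our prime dilates are related to such averages, but we use no
equidistribution theorem.

\subsection{Notational conventions}

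The integer $N$ is assumed to be large. Implied constants may depend on the
forms under consideration, on $K$, on the element $\lambda$ introduced in
\S\ref{sec:A}, and on the small positive numbers $\eps$ and $\eta$. They do not
depend on $\a$, except in Corollary~\ref{cor:alg}. The value of $\eps$ may
change from line to line. A quantity is \emph{negligible} if it is $O_A(N^{-A})$
for every $A$.

The symbol $\E$ denotes an average. In particular, $\E_n$ is the mean value of a
periodic function on $\OO$. We write $\Nm$ for the absolute norm of an element or
an ideal. For a real number, $\|\cdot\|$ is the distance to the nearest integer.

\section{Preliminaries}

We measure how well a real number can be approximated by means of
\[
X_j(\a)=\min_{q\ge1}\bigl(q+N^j\|q\a\|\bigr).
\]
Dirichlet's theorem gives $X_j(\a)\le2N^{j/2}$. We have
$X_j(c\a)\asymp X_j(\a)$ for any fixed nonzero rational $c$, and
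$X_{j-1}(h\a)\le X_j(\a)$ for $1\le h\le N$. If \eqref{eq:approx} holds, then
$\|q'\a\|\ge1/(2q)$ for $1\le q'<q/2$. Hence
\begin{equation}\label{eq:Xq}
X_j(\a)^{-1}\ll q^{-1}+qN^{-j}.
\end{equation}

\begin{lemma}\label{lem:count}
For $A,B>0$ one has
\[
\#\{1\le n\le A:\|n\a\|\le B\}\ll AB+\frac{A+N^jB}{X_j(\a)}.
\]
\end{lemma}

\begin{proof}
Each $n$ that is counted gives a point $(n,n\a-c)$ of a lattice of determinant
one, lying in $[-A,A]\times[-B,B]$. If these points span the plane, the
rectangle contains $O(AB)$ lattice points. Otherwise they are positive integer
multiples of one lattice point $(q,q\a-a)$ with $q\ge1$. Their number $t$ then
satisfies $tq\le A$ and $t|q\a-a|\le B$, so that $tX_j(\a)\le A+N^jB$.
\end{proof}

\begin{lemma}\label{lem:height}
For fixed $j\ge4$ one has
\[
\E_{1\le h\le N}X_{j-1}(h\a)^{-1}\ll N^\eps\bigl(X_j(\a)^{-1}+N^{-3/2}\bigr).
\]
\end{lemma}

\begin{proof}
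If $X_{j-1}(h\a)\le Z$, then $h$ divides some positive $n\le NZ$ with
$\|n\a\|\le ZN^{1-j}$. By Lemma~\ref{lem:count} and the divisor bound, the
number of such $h$ is
\[
\ll N^{1+\eps}Z\bigl(ZN^{1-j}+X_j(\a)^{-1}\bigr).
\]
Divide by $NZ$ and sum over dyadic $Z\ll N^{(j-1)/2}$.
\end{proof}

We also need three standard facts about $\OO$. First, a nonzero ideal has
$O(\log N)$ generators of size $N^{O(1)}$. Thus a nonzero element of size
$N^{O(1)}$ has $O(N^\eps)$ divisors of size $N^{O(1)}$. We refer to this too as
the divisor bound. For the same reason, when $1\le L\le N$,
\begin{equation}\label{eq:normsums}
\sum_{0<|\ell|\le L}\Nm(\ell)^{-1}\ll N^\eps,\qquad
\sum_{0<|\ell|\le L}\Nm(\ell)^{-1/2}\ll N^\eps L^{m/2}.
\end{equation}

Secondly, the difference of two distinct elements of an ideal $\ga$ has norm at
least $\Nm\ga$. On subdividing, it follows that any translate of the box
$\{x\in V:|\sigma x|\le Y_\sigma\}$ contains
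\begin{equation}\label{eq:box}
\ll1+(\Nm\ga)^{-1}\prod_\sigma Y_\sigma
\end{equation}
elements of $\ga$.

Thirdly, a set $\calR$ satisfying \eqref{eq:R} exists. The prime ideal theorem for
ray classes provides $\gg P/\log N$ prime ideals with norm in $[P,2P]$ and a
generator congruent to $1$ modulo $8$. The units congruent to $1$ modulo $8$
have finite index in $\OO^\times$, so the generators may be chosen with all their
conjugates of comparable size.

\section{The \texorpdfstring{$A$}{A}-process in fixed directions}\label{sec:A}

Given $K$ and $\lambda\in K^\times$, define, for real $\a$,
\[
T(\a)=\sup_{\zeta\in V}\Bigl|\sum_{n\in\OO}g(n/N)\psi(\lambda\a n^3+\zeta n)\Bigr|,
\qquad
\tau(\a)=\tau_{K,\lambda}(\a;N)=\Bigl(\frac{T(\a)}{N^m}\Bigr)^{2/m}.
\]
With this normalization, Weyl's exponent $3/4$ for cubic sums corresponds to
the bound $\tau(\a)\ll N^{-1/2+\eps}$. In this section we bound $S_F$ in terms
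of $\tau$. Write $\partial_\bfv=v_1\partial_x+v_2\partial_y$.

\begin{lemma}\label{lem:polar}
Let $F$ have degree $d\ge4$ and no linear factor of multiplicity $d-1$ or more.
Then there are $\bfv_1,\ldots,\bfv_{d-3}\in\Z^2$ for which the cubic form
$\partial_{\bfv_1}\cdots\partial_{\bfv_{d-3}}F$ has nonzero discriminant.
\end{lemma}

\begin{proof}
Write $F_x=EF_1$ and $F_y=EF_2$, with $F_1,F_2$ coprime. A linear factor of
multiplicity $e$ in $F$ has multiplicity $e-1$ in $E$, and $E$ has no other
linear factors. As $F$ has at least two distinct linear factors, the rational
map $F_1/F_2$ is nonconstant, and so has finitely many critical values. For all
but finitely many ratios $v_1:v_2$, the form $v_1F_1+v_2F_2$ is therefore
squarefree and coprime to $E$. For such $\bfv$, every linear factor of
$\partial_\bfv F$ has multiplicity at most $d-3$. This proves the lemma for
$d=4$, and the general case follows by induction.
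\end{proof}

\begin{lemma}\label{lem:reduce}
Let $F$ be non-degenerate of degree $d\ge4$. There are a positive integer $C$
and at most two pairs $(K,\lambda)$, all depending only on $F$, such that
\[
\Bigl|\frac{S_F(\a;N)}{N^2}\Bigr|^{2^{d-3}}\ll\frac1N+N^\eps\sum_{(K,\lambda)}\
\E_{1\le h_1,\ldots,h_{d-3}\le CN}\tau_{K,\lambda}(h_1\cdots h_{d-3}\a;CN).
\]
\end{lemma}

\begin{proof}
Suppose first that Lemma~\ref{lem:polar} applies, and take $C=1$. A box
$\calB\subseteq(0,N]^2$ meets $O(N)$ cosets of $2\Z\bfv$ in $\Z^2$. For any real
function $f$, Cauchy's inequality therefore gives
\[
\Bigl|\sum_{\bfn\in\calB}\e(f(\bfn))\Bigr|^2\ll N^3+N\sum_{1\le h\le N}
\Bigl|\sum_{\bfn\pm h\bfv\in\calB}\e\bigl(f(\bfn+h\bfv)-f(\bfn-h\bfv)\bigr)\Bigr|.
\]
The inner sum again runs over a box in $(0,N]^2$. We apply this with
$\bfv_1,\ldots,\bfv_{d-3}$ in turn. A symmetric difference lowers the degree of
each homogeneous part by odd amounts only. Hence
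\[
|S_F(\a;N)/N^2|^{2^{d-3}}\ll N^{-1}+\E_{\bfh}|S_\bfh|/N^2,
\]
where $S_\bfh$ is a sum over a box $\calB$ whose phase is
$h_1\cdots h_{d-3}\a G(\bfn)$ plus a real linear form. Here $G$ is a fixed
integral cubic form of nonzero discriminant.

It is classical that $G=\lambda_1L_1^3+\lambda_2L_2^3$, where
$\lambda_1\lambda_2\ne0$ and the independent linear forms $L_1,L_2$ are the
factors of the Hessian of $G$. If the Hessian splits over $\Q$, we take
$L_1,L_2$ integral, and then $\lambda_1,\lambda_2\in\Q$. Otherwise we take them
to be conjugate, with coefficients in the ring of integers of a quadratic field
$K$. In that case $G=\Tr(\lambda L_1^3/\delta_K)$ with
$\lambda=\lambda_1\delta_K$.

Put $Q=|L_1|^2+|L_2|^2$. The Fourier transform of the indicator function of
$\calB\cap\Z^2$ has $L^1$-norm $O(\log^2N)$. On $[0,1]^2$ the function $\exp Q$
agrees with a smooth function of compact support, whose Fourier transform is
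integrable. Thus the indicator function of $\calB$ is a superposition, of total
mass $O(\log^2N)$, of the functions $\exp(-Q(\bfn/N))$ times additive
characters.

In the quadratic case, $L_1$ maps $\Z^2$ onto a subgroup of finite index in
$\OO$, whose indicator function is an average of characters of $\OO$. Every
character of $\OO$ has the form $n\mapsto\psi(\zeta n)$. It follows that
\[
S_\bfh/N^2\ll N^\eps\tau_{K,\lambda}(h_1\cdots h_{d-3}\a;N).
\]
In the split case we argue in the same way with the map
$(L_1,L_2):\Z^2\to\Z^2$. The sum then factors, and
$S_\bfh/N^2\ll N^\eps(\tau_{\Q,\lambda_1}\tau_{\Q,\lambda_2})^{1/2}$, which
suffices.

If Lemma~\ref{lem:polar} does not apply, then $F=cL_1^{d-1}L_2$. The repeated
factor is rational, since $d-1>d/2$. We may thus take $c\in\Q^\times$ and
$L_1,L_2$ independent and integral. When $y=L_2(\bfn)$ is fixed, $u=L_1(\bfn)$
runs over a residue class in an interval. Detecting the residue class by
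characters, we get
\[
S_F(\a;N)\ll N+\sum_{1\le y\le CN}\ \sup_{I\subseteq[-CN,CN]}\ \sup_{\zeta\in\R}
\Bigl|\sum_{u\in I}\e(cy\a u^{d-1}+\zeta u)\Bigr|
\]
for a suitable $C$, where $I$ runs over intervals. We take $d-4$ symmetric
differences in $u$ and insert a Gaussian weight as before. With $y=h_{d-3}$ and
a fixed $\lambda\in\Q^\times$, this gives
\[
|S_F(\a;N)/N^2|^{2^{d-4}}\ll N^{-1}+N^\eps\E_\bfh
\tau_{\Q,\lambda}(h_1\cdots h_{d-3}\a;CN)^{1/2}.
\]
The lemma follows on squaring and applying Cauchy's inequality.
\end{proof}

In the next two sections $K$ and $\lambda$ are fixed. Replacing $(\lambda,\a)$
by $(c\lambda,\a/c)$, for a fixed positive integer $c$, changes $X_j(\a)$ by a
bounded factor. We may therefore assume that $\lambda\in\OO$.

\section{The \texorpdfstring{$B$}{B}-process over \texorpdfstring{$K$}{K}}

When $X_3(\a)$ is appreciably smaller than $N^{3/2}$, Poisson summation already
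improves on Weyl's exponent. The next lemma adapts to $K$ the argument of
\cite[\S3]{Heath2024}.

\begin{lemma}\label{lem:B}
With $X=X_3(\a)$, one has $\tau(\a)\ll N^\eps\bigl(X^{-1/2}+XN^{-2}\bigr)$.
\end{lemma}

\begin{proof}
Write $\a=a/q+\beta$ with $(a,q)=1$ and $X=q\Lambda$, where
$\Lambda=1+N^3|\beta|$. By Poisson summation, the sum defining $T(\a)$ equals
$\sum_{\ell\in\OO}\Sigma(\ell)J(\zeta-\ell/q)$, where
\[
\Sigma(\ell)=\E_n\psi\Bigl(\frac{a\lambda n^3+\ell n}q\Bigr),\qquad
J(\xi)=\int_Vg(z/N)\psi(\lambda\beta z^3+\xi z)\dd z.
\]

We first show that
\begin{equation}\label{eq:complete}
\Sigma(\ell)\ll q^{-m/2+\eps}\min\bigl\{q^{m/4},\,\Nm(\ell\OO+q\OO)\bigr\}.
\end{equation}
After two Weyl differencings, $|\Sigma(\ell)|^4$ is at most the proportion of
pairs $u,v\in\OO/q\OO$ with $q\mid6\lambda uv$. This is $O(q^{-m+\eps})$, which
gives the first bound.

For the second we use Hua's argument; see \cite[Lemma~4.1]{Vaughan1997}. The
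mean $\Sigma(\ell)$ factors over the prime powers $\gp^k\parallel q$. Put
$p=\Nm\gp$ and $e=\min(k,v_\gp(\ell))$. It is enough to show that each factor is
$O(p^{e-k/2})$. For $k=1$ this follows from Weil's bound when
$\gp\nmid6\lambda$, and is trivial otherwise. For $k\ge2$ put
$i=\lfloor k/2\rfloor$. Translation by $\gp^{k-i}$ shows that only those $n$ with
\[
3a\lambda n^2+\ell\equiv0\pmod{\gp^i}
\]
contribute. This congruence has $O(p^{e/2})$ roots modulo $\gp^i$, so the factor
is $O(p^{e/2-i})$. That is acceptable unless $k$ is odd, $e=0$ and
$\gp\nmid6\lambda$. In the latter case there are at most two roots, both units.
The mean over each of the corresponding classes modulo $\gp^i$ is a normalized
quadratic Gauss sum of modulus $p^{-1/2}$. This proves \eqref{eq:complete}.

Next we show that
\begin{equation}\label{eq:airy}
J(\xi)\ll N^m\Lambda^{-m/4}\prod_\sigma(1+N|\sigma\xi|)^{-1/4}.
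\end{equation}
The integral factors over the infinite places. At a place of degree $f$, we
need
\[
\int\exp(-f|z|^2)\,\e\bigl(\operatorname{Re}(uz^3+vz)\bigr)\dd z
\ll\bigl((1+|u|)(1+|v|)\bigr)^{-f/4},
\]
the integral being over $\R$ or $\C$. For $|u|\le1$ this follows by integration
by parts. For $|u|>1$ put $z_0=\max(|u|^{-1/3},|v/u|^{1/2})$ and
$\Omega=|u|z_0^3\ge1$, and substitute $z=z_0w$. The phase becomes
$\Omega\operatorname{Re}(u'w^3+v'w)$, where $|u'|=1$ and $|v'|\le1$, and where
$|v'|=1$ unless $\Omega=1$. The derivatives of order $j$ of the amplitude are
$O(\min(|w|^{-j},\Omega^{j/3}))$.

If $\Omega=1$, integration by parts in $|w|\ge1$ shows that the integral in $w$
is $O(1)$. If $\Omega>1$, the critical points lie on $|w|=3^{-1/2}$ and are
non-degenerate. Stationary phase near them \cite[Chapter~VIII]{Stein1993}, with
integration by parts elsewhere, gives $O(\Omega^{-f/2})$. In both cases the
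integral in $z$ is
\[
\ll z_0^f\Omega^{-f/2}=\min\bigl(|u|^{-f/3},|uv|^{-f/4}\bigr),
\]
and \eqref{eq:airy} follows.

Integration by parts also gives $J(\xi)\ll_AN^m(N|\xi|/\Lambda)^{-A}$. Thus the
terms with $N|\zeta-\ell/q|>N^\eps\Lambda$ are negligible. Divide the others
into $O(\log^mN)$ ranges in which $1+N|\sigma(\zeta-\ell/q)|\asymp M_\sigma$, and
put $M=\prod_\sigma M_\sigma\ll N^\eps\Lambda^m$. We apply \eqref{eq:box} to each
ideal dividing $q$. By \eqref{eq:complete} and \eqref{eq:airy}, each range
contributes
\[
\ll N^{m+\eps}\Lambda^{-m/4}M^{-1/4}q^{-m/2}\bigl(q^{m/4}+(q/N)^mM\bigr)
\ll N^\eps\bigl(N^mX^{-m/4}+X^{m/2}\bigr).
\]
This is the required bound for $T(\a)$.
\end{proof}

\section{The \texorpdfstring{$A$}{A}-process with prime steps}

We now estimate the mean of $\tau(h\a)$, assuming Theorem~\ref{thm:moment}. Fix
a small $\eta>0$. In this section $A\lessapprox B$ means $A\ll N^{O(\eta)}B$.
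With $R$, $P$ and $D$ as in \eqref{eq:param}, put
\[
U=\frac{N^{1+\eta}}R,\qquad \Delta=\frac{N^\eta}{RN^2},\qquad Y=N^{3/2}R^{-1/2}.
\]

\begin{lemma}\label{lem:prime-step}
For every real $\a$,
\[
\tau(\a)^m\lessapprox PN^{-m}+N^{-m/2}
\E_{\substack{k\in\OO\\0<|k|\le U}}\ \E_{\substack{z\in V\\|z|\le\Delta}}
\Phi(6\lambda\a k+z).
\]
\end{lemma}

\begin{proof}
Let $T$ be the sum in the definition of $T(\a)$, for a given $\zeta$, and let
$r\in\calR$. Split $T$ into residue classes modulo $2r$ and apply Cauchy's
inequality. The pairs congruent modulo $2r$ are exactly the pairs
$(n+rk,n-rk)$ with $n,k\in\OO$. Since $g(x+y)g(x-y)=g(x)^2g(y)^2$, we obtain
\[
\frac{|T|^2}{\Nm(2r)}\le\sum_{k\in\OO}g(rk/N)^2
\psi\bigl(2\lambda\a k^3r^3+2\zeta kr\bigr)\,\theta(6\lambda\a kr).
\]
Sum this over $r\in\calR$, and take the sum over $r$ inside. The term $k=0$
contributes $O(PN^m)$, and the terms with $|k|>U$ are negligible. By Fourier
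inversion, $r\mapsto g(rk/N)^2$ is an average of characters $r\mapsto\psi(sr)$.
Therefore
\begin{equation}\label{eq:T-Phi}
\frac{|T|^2}{\log N}\ll PN^m+PN^{m/2}\sum_{0<|k|\le U}\Phi(6\lambda\a k).
\end{equation}

For fixed $s$ and $t$, the sum in the definition of $\Phi(x)$ differs negligibly
from a linear combination $f(x)$ of characters $\psi(\mu x)$ with $|\mu|\le W$,
where $W\asymp RN^2\log^2N$. Choose a Schwartz function $\phi$ on $V$ whose
Fourier transform is $1$ on the unit ball. Then
$f(x)=\int f(x+z/W)\phi(z)\dd z$. The range $|z|>W\Delta$ is negligible, so
\[
\Phi(x)\lessapprox\E_{|z|\le\Delta}\Phi(x+z)+N^{-10}.
\]
The lemma follows from \eqref{eq:T-Phi}, since $PU^m\lessapprox N^m$.
\end{proof}

Now fix $\a$, and put
\[
\calH=\{1\le h\le N:X_3(h\a)>Y\}.
\]
Define a function $\rho\ge0$ on $V/\OO$, with $\int\rho\le1$, by requiring that
\[
\int f\rho=\frac1N\sum_{h\in\calH}\ \E_{0<|k|\le U}\ \E_{|z|\le\Delta}
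f(6\lambda h\a k+z)
\]
for all bounded measurable $f$. The next two lemmas show that $\rho$ is well
spread, and that the set $\gE$ contributes little.

\begin{lemma}\label{lem:spacing}
One has $\int\rho^2\lessapprox P^{40}$.
\end{lemma}

\begin{proof}
We may suppose that $\calH$ is nonempty, in which case $X_4(\a)>Y$. The integral
is bounded by a constant times $(NU^m)^{-2}\Delta^{-m}$ times the number of
$h,h',k,k'$ with $\|6\lambda\a(hk-h'k')\|\le2\Delta$. Express $6\lambda k$ and
$6\lambda k'$ in a $\Z$-basis of $\OO$. As $\a$ is real, the coordinates
separate, and so
\begin{equation}\label{eq:rho2}
\int\rho^2\ll(NU^m)^{-2}\Delta^{-m}\sum_{1\le h,h'\le N}Z(h,h')^m.
\end{equation}
Here $Z(h,h')$ counts pairs of integers $u,u'\ll U$ for which $hu-h'u'$ lies in
\[
\calS=\{n\in\Z:n\ll NU,\ \|n\a\|\ll\Delta\}.
\]
By Lemma~\ref{lem:count},
\[
\#\calS\lessapprox1+N^2/(RY)\ll M,\qquad\text{where }M=(N/R)^{1/2}.
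\]

Let $M_l$ be the number of multiples of $l$ in $\calS$. If $h=lv$ and $h'=lv'$
with $(v,v')=1$, then $Z(h,h')\ll M_l(1+U/\max(v,v'))$. Hence
\[
\sum_{h,h'}Z(h,h')^m\lessapprox N^2M^m
+U^m\sum_{l\le N}M_l^m\sum_{v,v'\le N/l}\max(v,v')^{-m}.
\]
When $m=1$, the last term is $\lessapprox UMN\lessapprox N^2M$. When $m=2$, the
innermost sum is $O(\log N)$, and the divisor bound gives
\[
\sum_{l\le N}M_l^2=\sum_{n,n'\in\calS}\#\{l\le N:l\mid n,\ l\mid n'\}
\lessapprox N+M^2\ll N.
\]
The last term is then $\lessapprox U^2N\lessapprox N^2M^2$. In both cases
\eqref{eq:rho2} yields
\[
\int\rho^2\lessapprox(R^3M)^m=\bigl(N^{1/2}R^{5/2}\bigr)^m=P^{40}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cusp}
One has $\int_\gE\Phi\rho\lessapprox P^{-1/12}$.
\end{lemma}

\begin{proof}
Let $h\in\calH$, $A\ge N^{8/5}$ and $B\ge N^{-7/5}$. We claim that, for any
$\mu_0\in V$,
\begin{equation}\label{eq:bohr}
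\#\{\mu\in\OO:|\mu-\mu_0|\le A,\ \|h\a\mu\|\le B\}\ll(AB)^m.
\end{equation}
Indeed, each coordinate $n$ of the difference of two such $\mu$ satisfies
$n\ll A$ and $\|nh\a\|\ll B$. Since $X_3(h\a)>Y\ge N^{7/5}$,
Lemma~\ref{lem:count} allows $O(AB)$ values of $n$.

Suppose that $6\lambda h\a k+z\in\gE$ for some $|z|\le\Delta$. Take $b$ as in the
definition of $\gE$, and put $\mu=6\lambda kb\ne0$. Since $D\Delta=N^\eta/D$ and
$NR^{1/6}=DR^{-1/3}$, we have
\[
\|h\a\mu\|\ll N^\eta/D,\qquad |\mu|\ll UD,\qquad
\min_\sigma|\sigma\mu|\ll UDR^{-1/3}.
\]
The last two conditions confine $\mu$ to $O(R^{(m-1)/3})$ balls of radius
$UDR^{-1/3}$. By \eqref{eq:bohr} and the divisor bound, the number of possible
$k$ is $\lessapprox U^mR^{-1/3}$. Therefore
\begin{equation}\label{eq:cusp-mass}
\int_\gE\rho\lessapprox R^{-1/3}.
\end{equation}

Next, expand $|\theta(x)|^2$, call the difference of the two variables $b$, and
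apply Poisson summation to the remaining Gaussian sum. This gives
\[
|\theta(x)|^2\ll N^m\,\#\{b\in\OO:|b|\le N^{1+\eta},\ \|2bx\|\le N^{\eta-1}\}.
\]
Take $x=r(6\lambda h\a k+z)$ with $r\in\calR$. A nonzero $b$ counted here gives a
nonzero element $\mu=12\lambda rkb$ with $|\mu|\lessapprox N^2$ and
$\|h\a\mu\|\lessapprox N^{-1}$. By \eqref{eq:bohr} and the divisor bound there
are $\lessapprox N^m$ such triples $(r,k,b)$. There are also $\lessapprox N^m$
triples with $b=0$. Since $\Phi(x)^2\ll P^{-1}N^{-m}\sum_r|\theta(rx)|^2$, it
follows that
\[
\int\Phi^2\rho\lessapprox\frac{N^m}{PU^m}\le1.
\]
By \eqref{eq:cusp-mass} and Cauchy's inequality, we conclude that
$\int_\gE\Phi\rho\lessapprox R^{-1/6}\le P^{-1/12}$.
\end{proof}

\begin{lemma}\label{lem:mean}
For every real $\a$,
\[
\E_{1\le h\le N}\tau(h\a)\ll N^\eps\bigl(X_4(\a)^{-1}+N^{-1-1/625}\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:B} and~\ref{lem:height} and Cauchy's inequality, the terms
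with $h\notin\calH$ contribute
\[
\ll N^\eps\bigl(X_4(\a)^{-1/2}+N^{-3/4}+YN^{-2}\bigr).
\]
This is acceptable, because $YN^{-2}=N^{-1/2-1/150}$.

Let $\Phi_1=\max\{\Phi-C_1P^{-1/12},0\}$ outside $\gE$, and let $\Phi_1=0$ on
$\gE$. H\"older's inequality, Theorem~\ref{thm:moment} and
Lemma~\ref{lem:spacing} give
\[
\int\Phi_1\rho\le\Bigl(\int\Phi_1^{50}\rho\Bigr)^{1/50}
\le\Bigl(\int\Phi_1^{100}\int\rho^2\Bigr)^{1/100}\lessapprox P^{-3/50}.
\]
Together with Lemma~\ref{lem:cusp}, this shows that
$\int\Phi\rho\lessapprox P^{-3/50}=N^{-m/1250}$. Now
Lemma~\ref{lem:prime-step} yields
\[
\frac1N\sum_{h\in\calH}\tau(h\a)\le
\Bigl(\frac1N\sum_{h\in\calH}\tau(h\a)^m\Bigr)^{1/m}\lessapprox N^{-1/2-1/1250}.
\]
It remains to choose $\eta$ small in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:alg}]
We start from Lemma~\ref{lem:reduce}, noting that replacing $N$ by $CN$ changes
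each $X_j$ by a bounded factor. Apply Lemma~\ref{lem:mean} to the average over
$h_{d-3}$. Then use Cauchy's inequality, and apply Lemma~\ref{lem:height} to each
of the other $d-4$ variables. The result is
\begin{equation}\label{eq:height-form}
S_F(\a;N)\ll N^{2+\eps}\bigl(X_d(\a)^{-1}+N^{-1-1/625}\bigr)^{2^{2-d}}.
\end{equation}
The theorem follows by \eqref{eq:Xq}.

If $\a$ has irrationality exponent less than $3.99$, then
$\|q\a\|\gg q^{-2.99}$, and so $X_4(\a)\gg N^{4/3.99}\ge N^{1+1/625}$. By Roth's
theorem \cite{Roth1955}, this covers all real algebraic irrationals.
\end{proof}

\section{Sums of eight binary quartic forms}

We use the case $d=4$ of Wooley's version of Hua's lemma
\cite[Theorem~2]{Wooley1999}. It gives, for every non-degenerate quartic form
$F$,
\begin{equation}\label{eq:hua}
\int_0^1|S_F(\a;N)|^4\dd\a\ll N^{5+\eps}.
\end{equation}

\begin{lemma}\label{lem:minor}
Let $F$ be a non-degenerate quartic form, and let $\mathfrak m$ be the set of
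$\a\in\R/\Z$ with $X_4(\a)>N^{1/10}$. Then
\[
\int_{\mathfrak m}|S_F(\a;N)|^8\dd\a\ll N^{12-1/625+\eps}.
\]
\end{lemma}

\begin{proof}
Where $X_4(\a)>N^{1+1/625}$, we have $|S_F|^4\ll N^{7-1/625+\eps}$ by
\eqref{eq:height-form}. This part of the integral is acceptable by
\eqref{eq:hua}.

For the rest we use Br\"udern's pruning argument \cite{Bruedern1988}. Write
$|S_F|^2=\sum_nc_n\e(n\a)$. Then $c_n\ge0$ and $\sum c_n=N^4$, while
$c_0\ll N^{5/2+\eps}$ by \eqref{eq:hua}. For $Z\ll N^{1+1/625}$, orthogonality
and the divisor bound give
\begin{align*}
\int_{X_4(\a)\le Z}|S_F|^2\dd\a
&\le\sum_{q\le Z}\int_{|\beta|\le Z/(qN^4)}\
\sum_{a\bmod q}|S_F(a/q+\beta;N)|^2\dd\beta\\
&\le\frac{2Z}{N^4}\sum_{q\le Z}\sum_{q\mid n}c_n\ll ZN^\eps.
\end{align*}
Where $Z/2<X_4(\a)\le Z$, we have $|S_F|^6\ll N^{12+\eps}Z^{-3/2}$ by
\eqref{eq:height-form}. That range therefore contributes
$O(N^{12+\eps}Z^{-1/2})$. Summing over dyadic $Z\ge N^{1/10}$ completes the proof.
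\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eight}]
For $(a,q)=1$ and $\gamma\in\R$ put
\[
A(a/q)=\prod_{i=1}^8q^{-2}S_{F_i}(a/q;q),\qquad
v(\gamma)=\prod_{i=1}^8\int_{[0,1]^2}\e(\gamma F_i(x,y))\dd x\dd y,
\]
and define
\begin{equation}\label{eq:SJ}
\mathfrak S(n)=\sum_{q\ge1}\sum_{\substack{a\bmod q\\(a,q)=1}}A(a/q)\e(-an/q),
\qquad \mathfrak J(u)=\int_\R v(\gamma)\e(-u\gamma)\dd\gamma.
\end{equation}
Let $\gM(Z)$ be the union of the arcs $\a=a/q+\gamma N^{-4}$ with $(a,q)=1$ and
$\max(q,|\gamma|)\le Z$. Take $Z=N^{1/10}$. The arcs of $\gM(2Z)$ are disjoint
and have total measure $O(Z^3N^{-4})$. On them, splitting into residue classes
modulo $q$ gives
\[
\prod_{i=1}^8S_{F_i}(\a;N)=N^{16}A(a/q)v(\gamma)+O(N^{15}Z^2).
\]
The integral of the error term over $\gM(2Z)$ is $O(N^{23/2})$. The complement
of $\gM(Z)$ lies in $\mathfrak m$. By H\"older's inequality and
Lemma~\ref{lem:minor}, the integral of $\prod|S_{F_i}|$ over this complement is
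$O(N^{12-1/625+\eps})$. This proves the stated formula, with $\mathfrak S$ and
$\mathfrak J$ truncated to $q\le Z$ and $|\gamma|\le Z$.

The same two estimates, applied on $\gM(2Z)\setminus\gM(Z)$, show that
\[
\sum_q\sum_{\substack{a\bmod q\\(a,q)=1}}\
\int_{Z<\max(q,|\gamma|)\le2Z}|A(a/q)v(\gamma)|\dd\gamma\ll N^{-1/625+\eps}.
\]
The integrand does not depend on $N$. We may thus replace $N$ by $2^{10i}N$ and
sum over $i\ge0$. This removes the truncation at an acceptable cost. It also
shows that the product of $\sum|A(a/q)|$ and $\int|v(\gamma)|\dd\gamma$ is finite.
Both factors are positive, so both are finite.
\end{proof}

\section{Bounds for sums of dilated theta sums}\label{sec:moment}

It remains to prove Theorem~\ref{thm:moment}. We apply Poisson summation to all
the sums $\theta(rx)$, using a single approximation to $x$. Each becomes a sum of
about $P^{1/2}$ terms, with phases involving the inverse of $r$ modulo the
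denominator. The moment then reduces to a count of sums of fractions
$\ell^2/r$.

The \emph{denominator} of $\gamma\in K$ is the ideal
$\gq=\{n\in\OO:n\gamma\in\OO\}$. For $r\in\OO$ and $\xi\in\gq^{-1}$ put
\[
\Gamma(r\gamma,\xi)=\E_n\psi(r\gamma n^2+\xi n).
\]
By Weyl differencing, $|\Gamma(r\gamma,\xi)|^2$ is at most the density of the
$n\in\OO$ with $2r\gamma n\in\OO$. Thus, for $r\ne0$,
\begin{equation}\label{eq:gauss-size}
|\Gamma(r\gamma,\xi)|^2\le\Nm(2r)/\Nm\gq.
\end{equation}
We need to know how these Gauss sums depend on $r$.

\begin{lemma}\label{lem:gauss}
Let $\gq$ be a nonzero ideal, and let $\gq_0$ be its largest divisor coprime
to $2$. To each $\gamma\in K/\OO$ with denominator $\gq$ one can attach an element
$y\in\gq$ and a function $\kappa_\gamma$ on $\gq^{-1}/2\gq^{-1}$, with the
following properties. Distinct $\gamma$ give distinct classes
$y\bmod4\gq^2$, and $\kappa_\gamma\ll(\Nm\gq)^{-1/2}$. Moreover, if
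$r\equiv1\pmod8$ and $r\bar r\equiv1\pmod{4\gq}$, then
\[
\Gamma(r\gamma,\xi)=\Bigl(\frac r{\gq_0}\Bigr)\kappa_\gamma(\xi)\,
\psi(-\bar ry\xi^2/4)\qquad(\xi\in\gq^{-1}),
\]
where $(\frac{\cdot}{\gq_0})$ is the quadratic residue symbol.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, we may choose the representative $\gamma$ so
that the integral ideal $\gamma\gq$ is coprime to $2\gq$. There is then a
$y\in\gq$ with $y\gamma\equiv1\pmod{4\gq}$. If $\gamma'$ gives the same class
modulo $4\gq^2$, then $y\gamma'\equiv1\pmod\gq$, and so
$\gamma\equiv\gamma y\gamma'\equiv\gamma'\pmod\OO$.

Put $u=\bar ry\xi\in\OO$. Then $r\gamma u\equiv\xi\pmod{4\OO}$, whence
\[
r\gamma(2n+u)^2/4\equiv r\gamma n^2+\xi n+\xi u/4\pmod\OO.
\]
Since $u\equiv y\xi\pmod2$, it follows that
\[
\Gamma(r\gamma,\xi)=\psi(-\bar ry\xi^2/4)
\E_{n\equiv y\xi\ (\mathrm{mod}\ 2)}\psi(r\gamma n^2/4).
\]
Let $\kappa_\gamma(\xi)$ be the value of the last mean at $r=1$. It depends only
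on $\xi$ modulo $2\gq^{-1}$, and it is $O((\Nm\gq)^{-1/2})$ by
\eqref{eq:gauss-size}.

Write $\gamma/4=\gamma_1+\gamma_2$, where $\gamma_1\in2^{-e}\OO$ for some $e\ge1$
and $\gamma_2$ has denominator $\gq_0$. The mean factors as
\[
\E_{n\equiv y\xi\ (\mathrm{mod}\ 2)}\psi(r\gamma_1n^2)\cdot\E_n\psi(r\gamma_2n^2).
\]
As $r\equiv1\pmod8$, the binomial series gives $r\equiv w^2\pmod{2^e}$ for some
$w\equiv1\pmod2$. The first factor is therefore independent of $r$. The second
is a Gauss sum with odd denominator, and equals $(\frac r{\gq_0})$ times its
value at $r=1$; see \cite[Theorem~155]{Hecke1981}.
\end{proof}

Put $L=R^{1/2}\log N$. For $r_1,\ldots,r_{100}\in\calR$ and
$\ell_1,\ldots,\ell_{100}\in\OO$ with $0<|\ell_i|\le L$, write
\[
\mathcal D=r_1\cdots r_{100}\Bigl(\sum_{i\le50}\frac{\ell_i^2}{r_i}
-\sum_{i>50}\frac{\ell_i^2}{r_i}\Bigr)\in\OO.
\]
For nonzero $b\in\OO$, let $\Xi(b)$ be the sum of $\prod_i\Nm(\ell_i)^{-1/2}$ over
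all such choices with $b\mid\mathcal D$.

\begin{lemma}\label{lem:fractions}
One has
\[
D^{-m}\sum_{0<|b|\le C_0D}\Xi(b)\ll N^\eps P^{50}.
\]
\end{lemma}

\begin{proof}
A choice with $\mathcal D\ne0$ is counted for $O(N^\eps)$ values of $b$. By
\eqref{eq:normsums}, these choices contribute
\[
\ll N^\eps D^{-m}\bigl(P\cdot P^{1/4}\bigr)^{100}=N^\eps P^{125-151/2}
\le N^\eps P^{50}.
\]

It remains to show that the choices with $\mathcal D=0$ have total weight
$O(N^\eps P^{50})$. Partition the indices $i$ into blocks according to the value
of $r_i$. Since $\mathcal D=0$, the block belonging to the prime $r$ satisfies
\begin{equation}\label{eq:block}
\sum_{i:\,r_i=r}\pm\ell_i^2\equiv0\pmod r.
\end{equation}
As $(2L)^m<\Nm r$, the elements $\ell$ with $|\ell|\le L$ are distinct modulo
$r$. In particular, no block has size one.

Consider a block of size $n\ge2$. Fix $r$ and all but two of its variables, and
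call these two $\ell,\ell'$. By \eqref{eq:block}, each of $\ell,\ell'$ determines
the other up to sign. Since
\[
2\Nm(\ell\ell')^{-1/2}\le\Nm(\ell)^{-1}+\Nm(\ell')^{-1},
\]
the pairs $\ell,\ell'$ have total weight $O(N^\eps)$, by \eqref{eq:normsums}.
Summing over $r$ and the other $n-2$ variables, we find that the block
contributes a factor
\[
\ll N^\eps P^{1+(n-2)/4}\le N^\eps P^{n/2}.
\]
The sizes of the blocks add up to $100$, and there are $O(1)$ partitions. This
proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Let $x\notin\gE$. Choose a solution of \eqref{eq:dirichlet} with $\Nm b$ least,
and put $\ga=b\OO+c\OO$. Then $\Nm\ga\ll1$. Indeed, if $\Nm\ga$ were large,
Minkowski's theorem would give a nonzero $u\in\ga^{-1}$ with $|u|<1$, and
$(ub,uc)$ would be a smaller solution. Thus $x=\gamma+\beta$, where $\gamma=c/b$
has denominator $\gq=b\ga^{-1}$, and
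\begin{equation}\label{eq:arc}
NR^{1/6}<|\sigma b|\le C_0D\quad\text{for all }\sigma,\qquad
|b\beta|\le1/D,\qquad \Nm\gq\asymp\Nm b.
\end{equation}
For each $b$ there are $O(1)$ possible ideals $\gq$. We fix $b$, $\gq$ and
$\beta$ satisfying \eqref{eq:arc}, and let $\gamma$ vary over the classes in
$K/\OO$ with denominator $\gq$.

For $r\in\calR$, Poisson summation gives
\[
\theta(r\gamma+r\beta)=\sum_{\xi\in\gq^{-1}}\Gamma(r\gamma,\xi)I_r(\xi),\qquad
I_r(\xi)=\int_Vg(z/N)^2\psi(r\beta z^2-\xi z)\dd z.
\]
The integral is a product of $m$ Gaussian integrals over $\R$, after a rotation
if $K$ is imaginary. Put $\Lambda_\sigma=N^{-1}+N|\sigma(r\beta)|$. Evaluating
these integrals, we find that
\[
I_r(\xi)\ll\prod_\sigma(N/\Lambda_\sigma)^{1/2}
\exp\bigl(-c_0|\sigma\xi|^2/\Lambda_\sigma^2\bigr)
\]
for a constant $c_0>0$. Write $\ell=b\xi\in\OO$ and
$L_\sigma=|\sigma b|\Lambda_\sigma$, and define $w_r$ by
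$I_r(\xi)=(N^m\Nm b)^{1/2}w_r(\ell)$. Then \eqref{eq:arc} gives
\[
w_r(\ell)\ll\prod_\sigma L_\sigma^{-1/2}
\exp\bigl(-c_0|\sigma\ell|^2/L_\sigma^2\bigr),\qquad
R^{1/6}\le L_\sigma\ll R^{1/2}.
\]
Consequently the terms with $|\ell|>L$ are negligible, and
\begin{equation}\label{eq:w}
w_r(0)\ll P^{-1/12},\qquad \sum_\ell|w_r(\ell)|\ll P^{1/4},\qquad
w_r(\ell)\ll\Nm(\ell)^{-1/2}\quad(\ell\ne0).
\end{equation}
Note that $w_r$ does not depend on $\gamma$.

Only $O(1)$ primes $r\in\calR$ divide $b$. By \eqref{eq:gauss-size} and
\eqref{eq:w}, they contribute $O(P^{-1/4})$ to $\Phi(\gamma+\beta)$. For each of
the other primes, choose $\bar r$ with $r\bar r\equiv1\pmod{4b}$ and apply
Lemma~\ref{lem:gauss}. The terms with $\xi=0$ contribute $O(P^{-1/12})$. Hence,
for a suitable $C_1$,
\begin{equation}\label{eq:Phi-Psi}
\max\bigl\{\Phi(\gamma+\beta)-C_1P^{-1/12},0\bigr\}\ll
\frac1P\sum_{\omega\in\gq^{-1}/2\gq^{-1}}\sup_{s,t}|\Psi_\omega(y;s,t)|,
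\end{equation}
where $y$ is the element attached to $\gamma$, and
\[
\Psi_\omega(y;s,t)=\sum_{\substack{r\in\calR\\r\nmid b}}
\psi(sr+tr^3)\Bigl(\frac r{\gq_0}\Bigr)
\sum_{\substack{\xi\in\omega\\0<|b\xi|\le L}}w_r(b\xi)\,\psi(-\bar ry\xi^2/4).
\]
There are $2^m$ classes $\omega$.

As a function of $(s,t)\in(V/\OO)^2$, the power $\Psi_\omega^{50}$ is a
trigonometric polynomial with $O(P^4)$ frequencies. Cauchy's inequality and
Parseval's identity therefore give
\[
\sup_{s,t}|\Psi_\omega|^{100}\ll P^4\iint|\Psi_\omega|^{100}\dd s\dd t.
\]
We sum over $\gamma$, and extend the sum by positivity to all
$y\in\gq/4\gq^2$. This group has $O(\Nm b)$ elements, and each map
$y\mapsto\psi(\bar ry\xi^2/4)$ is one of its characters. When
$|\Psi_\omega|^{100}$ is expanded, the sum over $y$ vanishes unless
\[
\frac14\Bigl(\sum_{i\le50}\bar r_i\xi_i^2-\sum_{i>50}\bar r_i\xi_i^2\Bigr)
\in\gq^{-1}.
\]
Since $\gq^{-1}\subseteq b^{-1}\OO$ and $\xi_i=\ell_i/b$, this condition implies
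that $b$ divides $\sum\pm\bar r_i\ell_i^2$, and hence that $b\mid\mathcal D$. By
the last bound in \eqref{eq:w},
\[
\sum_{y\in\gq/4\gq^2}|\Psi_\omega(y;s,t)|^{100}\ll\Nm(b)\,\Xi(b),
\]
uniformly in $s$, $t$ and $\beta$.

Finally, the set of $\beta$ with $|b\beta|\le1/D$ has measure
$O(D^{-m}/\Nm b)$. We integrate over $\beta$ and sum over $\gq$ and $b$. By
\eqref{eq:Phi-Psi} and Lemma~\ref{lem:fractions}, the integral in the theorem is
\[
\ll P^{-100}\cdot P^4\cdot D^{-m}\sum_{0<|b|\le C_0D}\Xi(b)\ll N^\eps P^{-46}.
\qedhere
\]
\end{proof}

\end{document}
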